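# Effective zero-cycles and Chow motives of hyper-Kähler varieties of Kummer type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Martin and Vial proved criteria for rational equivalence of effective zero-cycles on several explicit hyper-Kähler varieties. We prove such criteria, and their Main Conjecture, for every projective deformation of a generalized Kummer variety and for every projective fourfold of $K3^{[2]}$-type. The main step is to show that every variety of Kummer type has a finite-dimensional Chow motive, generated by its intermediate Jacobian.

## 1. Introduction

We work over $\mathbb C$, with rational Chow groups. Voisin's filtration $F_V^i\mathrm{CH}_0(X)$ consists of the cycles killed by every correspondence $\mathrm{CH}_0(X)\to \mathrm{CH}_0(Y)$ with $\dim Y<i$. Every Bloch–Beilinson filtration satisfies $F^i_{BB}\subset F_V^i$. For a hyper-Kähler variety $X$, the Main Conjecture of Martin–Vial [MV, Conj. 1.4] for this filtration reads

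$$z=\sum_{i=1}^m[x_i]-\sum_{i=1}^m[y_i]\in F_V^{2m+1}\mathrm{CH}_0(X)\quad\Longrightarrow\quad z=0.\tag{$*$}$$

The case $m=1$ is a conjecture of Voisin [Vo1, Conj. 2.11].

### Previous results

Building on Marian–Zhao [MZ] and Vial [Vi], Martin and Vial give explicit criteria for $z=0$ on moduli spaces of objects on K3 surfaces, on the generalized Kummer varieties $K_n(A)$, and on Fano varieties of lines on cubic fourfolds [MV, Thms. 2.6–2.8]. For these varieties and O'Grady's sixfolds $\widetilde K_v(A)$, they prove their conjecture for a filtration defined by a birational projector [MV, Thm. 2.3]. In dimension at least four, all these examples except the Fano varieties have Picard rank at least two. For other hyper-Kähler varieties, they obtain $(*)$ assuming Nori's conjecture, a nilpotence conjecture, and the Lefschetz standard conjecture in degree two [MV, Prop. 3.6].

Chen–Li–Zhang [CLZ] have since proved Bloch's conjecture for symplectic birational automorphisms of the Kummer-type varieties arising from twisted abelian surfaces. For arbitrary varieties of Kummer type, the strongest results I know concern homological equivalence. They culminate in the work of Floccari–Fu [FF2] and Wen–Wen [WW] on the Hodge conjecture. Such results do not control the kernel of the cycle class map.

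### New results

For $L\in \mathrm{CH}^2(X\times X)$, put $L_x=L_*[x]\in \mathrm{CH}^2(X)$.

**Theorem A.** *Let $X$ be any projective hyper-Kähler variety of generalized Kummer deformation type, of dimension $2n\ge4$. Let $h$ be ample, and let $S\subset X$ be a smooth surface cut out by multiples of $h$. There is a cycle $L\in \mathrm{CH}^2(X\times X)$ whose class lies in $H^2\otimes H^2$ and inverts $h^{2n-2}:H^2\to H^{4n-2}$. For every such $L$, every $m$, and all points $x_i,y_i$, the following are equivalent:*

- (a) $\sum_{i=1}^m[x_i]=\sum_{i=1}^m[y_i]$ *in* $\mathrm{CH}_0(X)$;
- (b) *this equality holds modulo* $F_V^{2m+1}\mathrm{CH}_0(X)$;
- (c) $\sum_i L_{x_i}^k=\sum_i L_{y_i}^k$ *in* $\mathrm{CH}^{2k}(X)$ *for* $1\le k\le\min(m,n)$;
- (d) $\sum_i (L_{x_i}|_S)^{\times k}=\sum_i (L_{y_i}|_S)^{\times k}$ *in* $\mathrm{CH}_0(S^k)$ *for* $1\le k\le\min(m,n)$.

*Moreover, the birational motive of $X$ is co-generated, in the sense of [MV], by a projector that acts on holomorphic forms as the projection onto $H^{2,0}$. Thus the conclusion of [MV, Thm. 2.3] also holds for $X$.*

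The proof rests on the next theorem. Let $J(X)$ be the intermediate Jacobian of $H^3(X)$, an abelian fourfold.

**Theorem B.** *For $X$ as in Theorem A, the Chow motive of $X$ is a direct summand of a sum of Tate twists of motives of powers of $J(X)$. In particular, it is finite-dimensional in the sense of Kimura.*

**Theorem C.** *Let $X$ be any projective fourfold of $K3^{[2]}$-type. There is a cycle $L\in \mathrm{CH}^2(X\times X)$ for which (a), (b) and (c), with $n=2$, are equivalent.*

Thus $(*)$ holds unconditionally for an entire deformation class in each dimension $2n\geq 4$, and for both known deformation classes of fourfolds. I do not treat general varieties of $K3^{[n]}$-type with $n\ge3$, or of O'Grady's types.

Sections 3 and 4 use Markman's hyperholomorphic sheaf [M2], Orlov's equivalence [Or], and Bülles's method of factoring a diagonal [Bü]. The new point is that the Yoneda products of Markman's sheaf along torus orbits survive deformation and force an identity in the Chow ring. Section 5 is modelled on a construction of Markman [M4]; see [Fo, DWZ] for related Kummer versions. The final power-sum argument is that of [Vo1, MV].

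## 2. Preliminaries

### 2.1. Correspondences through an abelian variety

For an abelian variety $J$, let $\mathcal I_J(X,Y)\subset \mathrm{CH}^*(X\times Y)$ be the span of the compositions of correspondences $X\to J^k\to Y$, with $k\ge0$ and arbitrary degrees. It is a graded two-sided ideal for composition, and depends only on the isogeny class of $J$. It is also closed under intersection products: the product of correspondences factoring through $J^k$ and $J^l$ factors through $J^{k+l}$ [Bü].

Theorem B says that $\Delta_X\in\mathcal I_{J(X)}$. By Kimura [Ki], it implies that homologically trivial self-correspondences of $X$ of degree zero are nilpotent.

### 2.2. Twisted sheaves

Our twists are locally constant 2-cocycles of roots of unity. They persist when the complex structure varies, and unitary connections on twisted bundles make sense. The corresponding gerbe has the same rational Chow groups as its base. Twisted perfect complexes therefore have Chern characters, and Riemann–Roch applies.

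**Lemma 2.1** (Markman [M1, Lemma 4]). *Let $Z$ be a smooth subvariety of even codimension $d\geq2$ in a smooth projective variety. Let $F=[V^0\xrightarrow{a}V^1\xrightarrow{b}V^2]$ be a complex of vector bundles of rank $2-d$. If $\operatorname{coker}b$ and $\operatorname{coker}a^\vee$ are line bundles on $Z$, then $c_d(-F)=[Z]$.*

This also applies to twisted complexes, by pull-back to a Severi–Brauer variety.

### 2.3. Manifolds of Kummer type

Let $K$ be of type $\mathrm{Kum}^n$, with $n\geq2$, and put $N=n+1$. Then $b_2(K)=7$. The automorphisms acting trivially on $H^2$ and $H^3$ form a group $\Gamma\cong(\mathbb Z/N)^4$, which deforms with $K$. On $K_n(A)$ it is $A[N]$.

If $g\in\Gamma$ has order $e>1$, each component of $K^g$ is a point when $e=N$, a K3 surface when $e=N/2$, and of type $\mathrm{Kum}^{N/e-1}$ otherwise. It suffices to check this on $K_n(A)$. There the invariant subschemes are the pull-backs of the length $N/e$ subschemes of $A/\langle g\rangle$ whose sum lies in a certain finite set.

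For projective $K$ we use two further facts.

**(J1)** The Kuga–Satake variety of $H^2_{\rm prim}(K)$ is isogenous to $J(K)^4$ [OG]. Rescaling a quadratic form does not change its even Clifford algebra. Hence two varieties of Kummer type and Picard rank one have isogenous intermediate Jacobians whenever their transcendental Hodge structures $H^2_{\rm tr}$ are isometric up to a rational scalar.

**(J2)** $J(K)$ is of Weil type with discriminant one, and moves in a complete family of such fourfolds [OG, M2]. For very general polarized $K$, its Hodge group is $SU(2,2)$ [vG, Thm. 6.11]. The Hodge conjecture holds for all powers of $J(K)$ [M2, Fl].

### 2.4. Two deformation lemmas

**Lemma 2.2.** *Let $(X,h)$ be polarized, of Kummer or $K3^{[2]}$-type. Let $\{K_t\}$ be an arbitrarily small Kuranishi family of the same deformation type. Then $X$ belongs to a locally complete polarized family $\{X_s\}$ over a smooth connected variety such that, for $s$ outside a meagre set,*

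$$\rho(X_s)=1,\qquad \operatorname{End}_{\rm Hdg}H^2_{\rm tr}(X_s)=\mathbb Q,\qquad X_s\cong K_t\ \text{ for some }t.$$

*Proof.* Take a locally complete family from the Hilbert scheme. Outside a meagre set, the first two conditions hold and the real period plane of $X_s$ contains no nonzero rational vector. The monodromy orbit of such a plane is dense in the period domain [Ve2]. After changing the marking by monodromy, $X_s$ therefore has the period of some $K_t$ in the same component of the marked moduli space. By global Torelli they are bimeromorphic. Since $X_s$ is projective of Picard rank one, they are isomorphic. ∎

We may also take $s$ very general in the algebraic sense. Any finite collection of cycles on products of $X_s$ and $J(X_s)$ then spreads over a generically finite cover of the base and specializes to $X$. Specialization preserves identities involving intersection and composition, cohomology classes, and the property of being supported on (divisor)$\times X$.

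**Lemma 2.3.** *Let $\mathcal U_t$ be a flat family of twisted sheaves on products $X_t\times X'_t$ of hyper-Kähler manifolds of dimension $2n$, with twists coming from the two factors. Allow equivariance for a finite group $G$ acting symplectically on $X'_t$. Put*

$$C_t=\bigl(R\pi_{12*}R\mathcal Hom(\pi_{13}^*\mathcal U_t,\pi_{23}^*\mathcal U_t)\bigr)^G.$$

*If $\mathcal U_0$ induces an equivalence onto the equivariant derived category, then $C_t[2n]$ is a line bundle on the diagonal for small $t$.*

*Proof.* This holds at $t=0$, because an equivalence composed with its adjoint is the identity. The $C_t$ are the derived fibres of one perfect complex. By Nakayama's lemma, after shrinking the base this complex is a shift of a locally cyclic sheaf, flat over the base. Its support is a flat deformation of the diagonal, so its fibres are smooth and connected of dimension $2n$. They contain the diagonal because $R\operatorname{Hom}(\mathcal U_{t,x},\mathcal U_{t,x})^G\ne0$. ∎

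## 3. The $\Gamma$-invariant part of the motive

Put $r=2n+2$ and $d=r+2$. Let $M$ be a smooth projective $d$-dimensional moduli space of stable sheaves $\mathcal F_x$ on an abelian surface $A$. The torus $J=A\times\hat A$ acts by translation and tensor product. We have $M=(J\times K)/\Gamma$, where $K$ is an Albanese fibre and $\Gamma\subset J$ is its stabilizer.

Let $F$ be the twisted complex on $M\times M$ with fibres $R\operatorname{Hom}(\mathcal F_x,\mathcal F_y)$. It satisfies Lemma 2.1 with $Z=\Delta_M$ [M1]. Off the diagonal, $F=E[-1]$ for a twisted bundle $E$ of rank $r$.

A connection is *hyperholomorphic* if its curvature has type $(1,1)$ for all complex structures induced by a given hyper-Kähler structure. The following is the content of Markman's deformation of $E$ along twistor paths.

**Theorem 3.1** ([M2, §§12–13, Thm. 13.3 and its proof]). *One can choose $A$ and $M$ with the following property. For every manifold $X$ of type $\mathrm{Kum}^n$, there are complex structures $I_0,\dots,I_s$ on $J$ and $K$, and corresponding holomorphic structures on $\mathbb P(E)$, such that:*

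1. *$I_0$ is the given structure, $(K,I_s)\cong X$, and $(J,I_s)$ is isogenous to $J(X)$.*
2. *$I_i$ and $I_{i+1}$ are induced by one product hyper-Kähler structure, flat on $J$ and $\Gamma$-invariant on $K$. All its complex structures preserve the standard symmetric pairing on $H_1(A\times\hat A)$.*
3. *At each $I_i$, the algebra $\mathcal End(E)$ extends reflexively to $M\times M$. For $i<s$ it is polystable. Its admissible Hermite–Einstein connection comes from a hyperholomorphic $PU(r)$-connection, which defines the holomorphic structure at $I_{i+1}$.*

Fix such a chain and a point $o\in M$.

**Lemma 3.2.** *We can take $E$ to be twisted by $\alpha^{-1}\boxtimes\alpha$, where $\alpha$ is a $\mu_r$-valued cocycle on $M$. The holomorphic structures and connections of Theorem 3.1 then lift to $E$, and the lifted connections are unitary and hyperholomorphic.*

*Proof.* Glue local universal sheaves by isomorphisms that preserve chosen local trivializations of $\det R\operatorname{Hom}(\mathcal F_o,\mathcal F_y)$. The resulting cocycle $\alpha$ takes values in $\mu_r$. Then $P=(\det F)^{-1}$ is an untwisted line bundle extending $\det E$, and it is trivial on $\{o\}\times M$. By Serre duality, exchanging the factors takes $P$ to $P^{-1}$. Thus $c_1(P)$ lies in $H^1(M)\otimes H^1(M)$ and defines a *symmetric* bilinear form $b$ on $H_1(J,\mathbb Q)$.

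Let $\mathcal P$ be the Poincaré bundle, and write $j=(a,\hat a)$ and $j'=(a',\hat a')$. Translating the variable on $A$ by $a$ gives an isomorphism of families on $J\times J$,

$$F(jo,j'o)\cong \mathcal P(a,\hat a'-\hat a)\otimes R\operatorname{Hom}(\mathcal F_o,(j'-j)\mathcal F_o),$$

up to twisted line bundles from the factors. The second tensor factor is pulled back by the difference map, so its contribution to $b$ is alternating. Hence $b$ is the symmetric part of the contribution of $\mathcal P(a,\hat a')$. This is a multiple of the standard pairing.

Choose a metric on $P$ whose curvature is the constant form representing $c_1(P)$. By Theorem 3.1(2), its Chern connection is hyperholomorphic at every step. A connection on $\mathbb P(E)$ and one on $\det E$ determine a connection on $E$. The same holds for $\bar\partial$-operators, so the lifted holomorphic structures agree where two steps meet. ∎

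Put $U=M\setminus Jo$. Let $W$ be the pull-back of $E$ under $J\times U\to M\times M$, $(j,y)\mapsto(jo,y)$. For each complex structure in the chain, set

$$H^*(y,y')=\operatorname{Ext}^*_J(W_y,W_{y'}).$$

**Lemma 3.3.** *The following hold for every $I_i$.*

1. *$\dim H^1(y,y)=2d$. For $y\ne y'$, the groups $H^1(y,y')$, $H^2(y,y')$, $H^3(y,y')$ have dimensions $r$, $dr$, $r$, and the other groups vanish.*
2. *There is a $d$-dimensional subspace $N_y\subset H^1(y,y)$ annihilating $H^*(y,y')$ and $H^*(y',y)$ for all $y'\ne y$. With $Q_y=H^1(y,y)/N_y$, composition induces isomorphisms, for $y\neq y'$,*

$$H^1(y,y')\otimes Q_y\ \cong\ H^2(y,y')\ \cong\ Q_{y'}\otimes H^1(y,y'),\qquad H^2(y,y')\ \cong\ Q_y^\vee\otimes H^3(y,y').\tag{1}$$

*Proof.* First take $I_0$. Let $\Xi:D^b(A\times A)\to D^b(J)$ be Orlov's equivalence: pull back by $(a,p)\mapsto(p-a,p)$, then apply the Fourier–Mukai transform with kernel $\mathcal P^{-1}$ in the variable $p$. The fibre of $\Xi(\mathcal F_o^\vee\boxtimes\mathcal F_y)$ at $j$ is $R\operatorname{Hom}(j\mathcal F_o,\mathcal F_y)$. So this object is $W_y[-1]$, up to a twisted line bundle on $J$ independent of $y$. The Künneth formula gives

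$$H^*(y,y')\cong R\otimes\operatorname{Ext}^*_A(\mathcal F_y,\mathcal F_{y'}),\qquad R=\operatorname{Ext}^*_A(\mathcal F_o^\vee,\mathcal F_o^\vee).\tag{2}$$

This is compatible with composition and holds in families.

The algebra $R$ has dimensions $1,d,1$, and $R^1\times R^1\to R^2$ is perfect. For $y\ne y'$, the second factor in (2) is $r$-dimensional and concentrated in degree one. Both assertions follow, with $N_y=\operatorname{Ext}^1_A(\mathcal F_y,\mathcal F_y)$.

Now consider one step of the chain. The orbit map $J\to M$ is holomorphic for all induced complex structures. So each $\mathcal Hom(W_y,W_{y'})$ is an untwisted hyperholomorphic vector bundle on the compact hyper-Kähler torus $J$. By Verbitsky [Ve1, Prop. 6.3], the $k$-th direct image of its twistor transform on $\mathbb P^1$ is a direct sum of copies of $\mathcal O(k)$. In particular, all direct images commute with base change.

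Composition is then a morphism $\mathcal O(k)^{\oplus u}\otimes\mathcal O(l)^{\oplus v}\to\mathcal O(k+l)^{\oplus w}$, so it has constant coefficients. Thus the spaces $H^*(y,y')$, together with all their compositions, are independent of the point of $\mathbb P^1$ up to isomorphism. Both assertions pass from $I_i$ to $I_{i+1}$. ∎

**Proposition 3.4.** *Suppose $(K,I_s)$ is projective. For this complex structure, $\Delta_M\in\mathcal I_J$. Consequently, the sum of the graphs of the elements of $\Gamma$ lies in $\mathcal I_J(K,K)$.*

*Proof.* Both $J$ and $M$ are projective. The bundle $E$ extends coherently across the diagonal, so it is algebraic. On $U\times U$, let $G$ be the twisted perfect complex with fibres $R\operatorname{Hom}_J(W_y,W_{y'})$. Riemann–Roch gives

$$\xi:=\tfrac1r\operatorname{ch}(G)=\tfrac1r\,\pi_{23*}\bigl(\pi_{12}^*\operatorname{ch}(W^\vee)\cdot\pi_{13}^*\operatorname{ch}(W)\bigr).\tag{3}$$

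Extend the two Chern characters to cycles on $J\times M$. This shows that $\xi$ is the restriction of an element of $\mathcal I_J(M,M)$. By §2.1, so is $c_d(\xi)$, where $c_d$ is the universal polynomial expressing the $d$-th Chern class in terms of the Chern character.

By Lemma 3.3 and Grauert's theorem, the cohomology sheaves $\mathcal H^1,\mathcal H^2,\mathcal H^3$ of $G$ are locally free off the diagonal. Likewise the $H^1(y,y)$ form a vector bundle on $U$. For any $y'\ne y$, the space $N_y$ is the kernel of

$$H^1(y,y)\to\operatorname{Hom}(H^1(y,y'),H^2(y,y')).$$

This map has constant rank. So the $Q_y$ form an algebraic vector bundle $Q$ on $U$, and the maps (1) are isomorphisms of twisted bundles.

Fix $y_0\in U$ and put $U'=U\setminus\{y_0\}$. Restrict the first two isomorphisms in (1) to $U'\times\{y_0\}$. Since $\operatorname{ch}(\mathcal H^1)$ is invertible, we get $\operatorname{ch}(Q)=d$ on $U'$. On $U'\times U'\setminus\Delta$, (1) now gives

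$$\operatorname{ch}\mathcal H^2=d\operatorname{ch}\mathcal H^1=d\operatorname{ch}\mathcal H^3,\qquad\text{hence}\qquad \xi=\tfrac{d-2}{r}\operatorname{ch}\mathcal H^1=\operatorname{ch}\mathcal H^1.$$

The bundle $\mathcal H^1$ has rank $r<d$, so $c_d(\xi)$ vanishes off the diagonal. By localization,

$$c_d(\xi)=\lambda\,\Delta_{U'}\quad\text{in }\mathrm{CH}^d(U'\times U')$$

for some $\lambda\in\mathbb Q$.

By (3), the cohomology class of $\xi$ depends only on the smooth twisted bundle $E$, so we may compute it at $I_0$. There (2) gives $G\cong R\otimes F$, and hence $\xi=\operatorname{ch}(-F)$. By Lemma 2.1, $c_d(\xi)=[\Delta_{U'}]$ in cohomology.

This class is nonzero. Indeed, the kernel of $H^*(M)\to H^*(U')$ has dimension at most $2^8+1$, because the complement is an abelian fourfold and a point. A tensor that vanishes on $U'\times U'$ therefore has rank at most $2(2^8+1)$. But $[\Delta_M]$ has rank $\dim H^*(M)=2^8\dim H^*(K)^\Gamma\ge3\cdot2^8$. Thus $\lambda=1$.

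It follows that, modulo $\mathcal I_J$, the cycle $\Delta_M$ is supported on $(Z\times M)\cup(M\times Z)$, where $Z=Jo\sqcup\{y_0\}$. Such a cycle factors through $Z$, and $Jo$ is isogenous to $J$. So $\Delta_M\in\mathcal I_J$.

Finally, let $q:J\times K\to M$ be the quotient map. Push-forward along $K\hookrightarrow M$, followed by $q^*$ and projection to $K$, is the sum of the graphs of the elements of $\Gamma$. ∎

## 4. The fixed K3 surfaces

The induction in §5 also needs the following result. Finite-dimensionality was known for certain subfamilies of these surfaces [FF1, Gu].

**Proposition 4.1.** *Let $K$ be projective of type $\mathrm{Kum}^n$, let $g\in\Gamma$ have order $e=N/2$, and let $Y$ be a component of $K^g$. Then $\Delta_Y\in\mathcal I_{J(K)}$.*

*Proof.* Use a chain from Theorem 3.1 ending at $K$. The manifold $M_Y=J\cdot Y$ is a six-dimensional component of $M^g$. It has the finite étale cover

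$$\widetilde M=J\times Y\longrightarrow M_Y,\qquad (j,y)\mapsto(ej)\cdot y.$$

Let $\widetilde\Delta\subset\widetilde M\times\widetilde M$ be the preimage of the diagonal.

*Step 1: a splitting at $I_0$.* Write $g=(a,\hat a)$. The lines $\operatorname{Hom}(g\mathcal F_x,\mathcal F_x)$ form a line bundle $\Lambda$ on $M_Y$, with $\Lambda^e$ trivial. Commuting $g$ past the action of $J$ shows that the pull-back of $\Lambda$ along an orbit map is $(\mathcal P_{\hat a}\boxtimes\mathcal P_a^{-1})^{\pm1}$. This has order exactly $e$. Since $Y$ is simply connected, $\Lambda$ becomes trivial on $\widetilde M$. The deck transformations $J[e]$ act on a trivialization through a character of order $e$.

The trivialization and the functor $g$ define an automorphism $\theta$ of the pull-back of $F$ to $\widetilde M\times\widetilde M$, with $\theta^e=1$. Write this pull-back as the sum $\bigoplus_{\zeta^e=1}F_\zeta$ of its eigensummands. Translations by $J[e]$ in one factor permute these summands transitively. Each $F_\zeta$ therefore has rank $-r/e=-4$, and $\operatorname{ch}F_\zeta=\frac1e\operatorname{ch}F$ in cohomology.

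At a point of $\widetilde\Delta$, the automorphism $\theta$ acts by the same scalar on $\operatorname{Hom}$ and on $\operatorname{Ext}^2=\operatorname{Hom}\otimes H^2(\mathcal O_A)$. So Lemma 2.1 applies to $F_\zeta$, with $Z$ the union of the components of $\widetilde\Delta$ where that scalar is $\zeta$. This union is nonempty for some $\zeta$. Hence

$$c_6\bigl(\tfrac1e\operatorname{ch}(-F)\bigr)\ne0\quad\text{in }H^{12}(M_Y\times M_Y).\tag{4}$$

*Step 2: transport to $I_s$.* At $I_0$, the functor $g$ lifts the isometry $(g,g)$ of $M\times M$ to a holomorphic automorphism $\tilde g$ of $\mathbb P(E)$. Admissible Hermite–Einstein connections are unique [BS]. Inductively, $\tilde g$ preserves each connection of the chain and remains holomorphic. At $I_s$ it is algebraic, by reflexive extension and GAGA.

Off $\widetilde\Delta$, write $F_\zeta=E_\zeta[-1]$. The $\mathbb P(E_\zeta)$ are the components of the fixed locus of $\tilde g$ on the pulled-back projective bundle. The smooth subbundles $E_\zeta$ are therefore algebraic at $I_s$. They are still permuted transitively by $J[e]$.

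*Step 3: the diagonal at $I_s$.* For $k\le6<d$, the class $\operatorname{ch}_k(E)$ extends uniquely across $\Delta_M$, both in the Chow group and in cohomology. Put $\xi_k=\frac1e\operatorname{ch}_k(E)|_{M_Y\times M_Y}$. These classes lie in $\mathcal I_J$ because $\Delta_M$ does.

Torsion translations act trivially on the rational Chow groups of $\widetilde M\times\widetilde M$, and hence on those of the complement of $\widetilde\Delta$. On that complement, $\xi_k$ therefore pulls back to $\operatorname{ch}_k(E_\zeta)$. Since $E_\zeta$ has rank four, $c_6(\xi)$ vanishes off the diagonal of $M_Y$. So $c_6(\xi)=\lambda\Delta_{M_Y}$, and $\lambda\ne0$ by (4). Thus $\Delta_{M_Y}\in\mathcal I_J$.

As in Proposition 3.4, the sum of the graphs of the elements of $\operatorname{Stab}_\Gamma(Y)$ lies in $\mathcal I_J(Y,Y)$. Finite-order symplectic automorphisms of a projective K3 surface act trivially on $\mathrm{CH}_0$ [Vo2, Hu]. By Bloch–Srinivas and $H^1(Y)=0$, each graph differs from $\Delta_Y$ by a sum of exterior products of cycles. These factor through a point, so $\Delta_Y\in\mathcal I_J$. ∎

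## 5. Proof of Theorem B

### 5.1. A Fourier–Mukai bundle

In this section put $K=K_n(A)$, $K'=K_n(\hat A)$, and $\Gamma'=\hat A[N]$. Let $B\subset A^N$ and $B'\subset\hat A^N$ be the kernels of the sum maps. The dual of $B$ is $B'/\Gamma'$.

The Bridgeland–King–Reid–Haiman equivalence $D^b(K)\cong D^b_{S_N}(B)$ has kernel $\mathcal O_Z$, where $Z\subset K\times B$ is finite and flat of degree $N!$ over $K$; see [Me, §6]. Define $Z'$ in the same way. Combining these with Mukai's equivalence, and passing to equivariant categories [Pl], gives

$$D^b(K)\cong D^b_{S_N}(B)\cong D^b_{S_N\times\Gamma'}(B')\cong D^b_{\Gamma'}(K').$$

In the last step we use the transposed kernel $\mathcal O_{Z'}$. The composite kernel $\mathcal U$ is obtained by pulling the Poincaré bundle $\mathcal P$ back to $Z\times Z'$, pushing it to $K\times K'$, and taking $S_N$-invariants. It is therefore a $\Gamma'$-equivariant vector bundle of rank $N!$.

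Put $\kappa_2=\operatorname{ch}_2(\mathcal U)-c_1(\mathcal U)^2/(2\,N!)$. This class depends only on $\mathbb P(\mathcal U)$.

**Lemma 5.1.** *The component of $\kappa_2$ in $H^{0,2}(K)\otimes H^{2,0}(K')$ is nonzero.*

*Proof.* Let $B^\circ$ and $B'^\circ$ be the loci where $S_N$ acts freely. Their complements have codimension two, so they have the same $H^2$ as $B$ and $B'$. The pull-back of $\mathcal U$ to $B^\circ\times B'^\circ$ is $\bigoplus_{w\in S_N}(1\times w)^*\mathcal P$. Its first Chern class vanishes because $H^1(B')^{S_N}=0$. So $\kappa_2$ pulls back to $\frac12\sum_w(1\times w)^*c_1(\mathcal P)^2$.

The tensor $c_1(\mathcal P)^2\in H^2(B)\otimes H^2(B')$ is nondegenerate and invariant under the diagonal action of $S_N$. The sum is therefore nondegenerate on $H^2(B)^{S_N}\otimes H^2(B')^{S_N}$. These invariant spaces contain the pull-backs of the symplectic forms and their conjugates. ∎

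**Lemma 5.2.** *Over a small Kuranishi family $\{K_t\}$ of $K$, the projective bundle $\mathbb P(\mathcal U)$ extends to a family of $\Gamma'$-equivariant projective bundles on $K_t\times K'_t$, for a suitable deformation $\{K'_t\}$ of $K'$.*

*Proof.* Since $\mathcal U$ is the kernel of an equivalence,

$$H^2(\mathcal End\,\mathcal U)^{\Gamma'}\cong HH^2(K)=H^2(\mathcal O_K)\oplus H^1(T_K)\oplus H^0(\wedge^2T_K).$$

This space has dimension seven. Its trace summand $H^2(\mathcal O_{K\times K'})$ has dimension two. So the obstruction space $\mathrm{Ob}=H^2(\mathcal End_0\,\mathcal U)^{\Gamma'}$ for the equivariant projective bundle has dimension five.

Contraction with the traceless Atiyah class gives a map $H^1(T_{K'})\to\mathrm{Ob}$. If $v$ lies in its kernel, then $v\lrcorner\,\kappa_2=0$. By Lemma 5.1, $v$ then contracts the symplectic form of $K'$ to zero, so $v=0$. Since $h^1(T_{K'})=5$, the map is an isomorphism.

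Consider a deformation of the triple $(K,K',\mathbb P(\mathcal U))$ over an Artin ring, together with a lift of $K$ across a small extension. Lift $K'$ arbitrarily. This is possible by unobstructedness, and the action of $\Gamma'$ lifts with it. Changing the lift by $v$ changes the obstruction to lifting the bundle by the image of $v$ in $\mathrm{Ob}$. So some lift of $K'$ makes the obstruction vanish.

Small deformations of $\mathbb P(\mathcal U)$ are projective bundles over products of deformations of $K$ and $K'$. We have thus shown that the equivariant Kuranishi space of the compact manifold $\mathbb P(\mathcal U)$ maps smoothly to $\operatorname{Def}(K)$. Take a local section. ∎

Since $K$ is simply connected, the class of this projective bundle in $H^2(K\times[K'/\Gamma'],\mu_{N!})$ is a sum of classes from the two factors. So the family lifts to twisted equivariant vector bundles $\mathcal U_t$ as in Lemma 2.3. The bundle $\mathcal U_0$ differs from $\mathcal U$ only by twisted line bundles from the factors. Shrink the base so that Lemmas 2.3 and 5.1 hold for all $t$.

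### 5.2. The induction

We argue by induction on $n\geq2$. By Lemma 2.2 and specialization, it suffices to treat $X=K_t$ when it is projective of Picard rank one and $\operatorname{End}_{\rm Hdg}H^2_{\rm tr}(X)=\mathbb Q$. Put $X'=K'_t$.

The class $\kappa_2$ gives an injective Hodge morphism $H^2_{\rm tr}(X)\to H^2(X')$. By the assumption on endomorphisms, it preserves the Beauville–Bogomolov forms up to a scalar. Evaluating on the symplectic form and its conjugate shows that this scalar is positive. The image thus has signature $(2,4)$, and its orthogonal complement is a positive rational line of type $(1,1)$. By Huybrechts's projectivity criterion, $X'$ is projective. By (J1), $J(X')$ is isogenous to $J(X)$.

Lemma 2.3 gives $\operatorname{ch}_{2n}(C_t)=\Delta_X$. The Lefschetz–Riemann–Roch formula [BFQ] gives, with complex coefficients,

$$\operatorname{ch}(C_t)=\frac1{|\Gamma'|}\sum_{g\in\Gamma'}\ \sum_{Y\subset X'^g}\pi_{12*}\Bigl(\pi_{13}^*\operatorname{ch}_g(\mathcal U_t^\vee|_{X\times Y})\cdot\pi_{23}^*\operatorname{ch}_g(\mathcal U_t|_{X\times Y})\cdot\pi_3^*\tau_{g,Y}\Bigr).\tag{5}$$

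Here $Y$ runs over the components of the fixed locus, and $\tau_{g,Y}$ is a class on $Y$. The class $\operatorname{ch}_g$ is the sum of the Chern characters of the eigenbundles of $g$, weighted by the eigenvalues. These eigenbundles exist because $X\times Y$ is simply connected, so the projective action of $g$ lifts to an automorphism of determinant one.

Each term of (5) is a correspondence factoring through $Y$. We check that it lies in $\mathcal I_{J(X)}\otimes\mathbb C$.

- If $g=1$, the class $\operatorname{ch}(\mathcal U_t)$ is $\Gamma'$-invariant. So the term factors through the averaging projector of $\Gamma'$ on $X'$. Apply Proposition 3.4.
- If $Y$ is a point, the assertion is immediate.
- If $Y$ is a K3 surface, apply Proposition 4.1.
- Otherwise $Y$ is of Kummer type and of smaller dimension, so $\Delta_Y\in\mathcal I_{J(Y)}$ by induction. Restriction identifies $H^2_{\rm tr}(X')$ with $H^2_{\rm tr}(Y)$, and again preserves the forms up to a scalar. By (J1), $J(Y)$ is isogenous to $J(X)$.

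Thus $\Delta_X\in\mathcal I_{J(X)}\otimes\mathbb C$. Applying a $\mathbb Q$-linear retraction $\mathbb C\to\mathbb Q$ gives $\Delta_X\in\mathcal I_{J(X)}$. ∎

## 6. Proof of Theorem A

Theorem B and (J2) imply the Hodge conjecture for all products of copies of $X$ and $J(X)$. In particular, $L$ exists.

Let $\sigma$ be the symplectic form. By the Fujiki relations, the numbers

$$\mu_k=\Bigl(\int_X\sigma\bar\sigma\, h^{2n-2}\Bigr)^k\Big/\int_X(\sigma\bar\sigma)^k h^{2n-2k}$$

are rational and constant in polarized families. Following Voisin [Vo1], set

$$P_L=\sum_{k=0}^n\mu_k\,L^k\cdot p_2^*h^{2n-2k},\qquad\text{so that}\qquad (P_L)_*[x]=\sum_{k=0}^n\mu_k\,h^{2n-2k}L_x^k.\tag{6}$$

The component of $[L]$ in $H^{2,0}\otimes H^{0,2}$ is $\sigma\otimes\bar\sigma\big/\int\sigma\bar\sigma h^{2n-2}$. Hence $P_L^*\sigma^k=\sigma^k$ for all $k$.

**Lemma 6.1.** *The cycle $\Delta_X-P_L$ is homologous to a cycle supported on $D\times X$, for some divisor $D$.*

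*Proof.* By specialization we may assume that $(X,h)$ is very general. Put $V=H^1(J(X),\mathbb Q)$. By (J2), the complexified Hodge group is $SL_4$, and $V_{\mathbb C}$ is the sum of the standard representation and its dual. The operator acting as $p-q$ on $H^{p,q}$ is conjugate to $\operatorname{diag}(1,1,-1,-1)\in\mathfrak{sl}_4$. By Theorem B, this Hodge group acts on $H^*(X)$.

Let $H\subset H^k(X,\mathbb Q)$ be a simple Hodge substructure with $H^{k,0}=0$. Choose an irreducible constituent of $H_{\mathbb C}$, with highest weight $a_1\omega_1+a_2\omega_2+a_3\omega_3$. The largest value of $p-q$ on it is $l=a_1+2a_2+a_3$. So $k=l+2c$ with $c\ge1$. This constituent occurs in $V_{\mathbb C}^{\otimes l}$. Since $H$ is simple, it is a direct summand of $V^{\otimes l}(-c)$.

The image of $(\Delta_X-P_L)^*$ contains no nonzero holomorphic form. On $H^k(X)$, this map is therefore a sum of compositions of Hodge morphisms

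$$H^k(X)\to V^{\otimes l}(-c)\to H^k(X),\qquad c\ge1.$$

All these morphisms are algebraic.

Let $C\subset J(X)$ be a smooth complete intersection curve. By the Lefschetz $(1,1)$-theorem, $V$ is a direct summand of $H^1(C)$ through algebraic correspondences. So the second arrow factors through a cycle of codimension $l+c$ on $X\times C^l$. Such a cycle has dimension $2n-c$ and does not dominate $X$. Each composition is thus represented by a cycle supported over a proper closed subset of the first factor. ∎

By Theorem B and Kimura's nilpotence theorem, $\Delta_X-P_L$ is the sum of a nilpotent correspondence and a cycle supported on $D\times X$. The latter is zero as a birational correspondence. We conclude that

$$P_L\text{ is an automorphism of the birational motive of }X,\text{ and hence of }\mathrm{CH}_0(X).\tag{7}$$

This holds for every cycle $L$ with the prescribed class.

**(a) ⇒ (b), (c).** This is immediate.

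**(c) ⇒ (a).** In a commutative $\mathbb Q$-algebra, the first $m$ power sums of $m$ elements determine all their power sums. So the equality in (c) holds for every $k\le n$. By (6), $P_L$ kills $\sum[x_i]-\sum[y_i]$. Now apply (7).

**(b) ⇒ (d).** The map $[x]\mapsto(L_x|_S)^{\times k}$ is induced by a correspondence to $S^k$, which has dimension $2k\le2m$.

**(d) ⇒ (a).** Let $\iota:S\hookrightarrow X$ be the inclusion and write $[S]=\nu h^{2n-2}$. The cycle $L'=\nu^{-1}L\circ\iota_*\iota^*\circ L$ has the same class as $L$. Moreover, $(L'_x)^k$ is the image of $(L_x|_S)^{\times k}$ under a correspondence independent of $x$. So (d) implies (c) for $L'$, which implies (a).

**Co-generation.** The class of $L\cdot p_2^*h^{2n-2}$ acts by pull-back as the projector onto $H^2$. By nilpotence it lifts to an idempotent correspondence $\varpi$. The cycle $L\circ\varpi$ has the same class as $L$. Writing $\delta_k:X\to X^k$ for the diagonal map, we have

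$$P_{L\circ\varpi}=\sum_{k=0}^n\Theta_k\circ\varpi^{\otimes k}\circ\delta_k,\qquad\text{where}\quad \Theta_k(x_1,\dots,x_k)=\mu_kh^{2n-2k}L_{x_1}\cdots L_{x_k}.$$

By (7), the morphism of birational motives $\bigoplus_{k\le n}\varpi^{\otimes k}\circ\delta_k$ is split injective. This is the definition of co-generation. The conclusion of [MV, Thm. 2.3] now follows from [MV, Prop. 2.2]. ∎

**Corollary 6.2.** *Every finite-order symplectic automorphism $f$ of a projective variety of Kummer type acts trivially on $\mathrm{CH}_0$.*

*Proof.* Average $L$ over the powers of $f\times1$. Since $f$ acts trivially on $H^2_{\rm tr}$, this changes $[L]$ by an element of $\mathrm{NS}\otimes \mathrm{NS}$. Correct the average by exterior products of divisors, which act as zero on $\mathrm{CH}_0$. The new cycle has the class of $L$ and satisfies $L_{f(x)}=L_x$. Apply Theorem A with $m=1$. ∎

## 7. Proof of Theorem C

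Let $X_0$ be the Hilbert square of a projective K3 surface of Picard rank one. Let $F$ be the complex on $X_0\times X_0$ with fibres $R\operatorname{Hom}(I_x,I_y)$. Then $E_0=\mathcal H^1(F)$ is reflexive of rank two, and $\mathcal H^2(F)$ is a line bundle on the diagonal. We use three known results.

- $E_0$ is the kernel of an autoequivalence of $D^b(X_0)$ (Addington [Ad]).
- $E_0$ extends over a small Kuranishi family of $X_0$ to a flat family of twisted sheaves $E_t$, locally free off the diagonal. This is due to Markman–Mehrotra [MM], using the stability theorem of [M3]; it was made unconditional in [MMV].
- A codimension-two cycle vanishes if its restriction to every smooth surface vanishes (Joshi [Jo], in the form used in [Vo1, §2]).

Normalize $E_t$ to be $\mu_2$-twisted with trivial determinant, and twist $F$ accordingly. Let $\tau$ exchange the factors. Serre duality gives $\tau^*E_0\cong E_0^*\cong E_0$. This isomorphism extends to small $t$, because $\operatorname{Ext}^1(E_0,E_0)=HH^1(X_0)=0$.

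Take $t$ small with $X_t$ projective. Put $L=c_2(E_t)$, which is a symmetric cycle, and $u=\operatorname{ch}(E_t)$. Off the diagonal, $E_t$ is a rank-two bundle with $c_1=0$. Localization therefore gives

$$u_{\le4}=2-L+\tfrac1{12}L^2+\lambda\Delta$$

for some $\lambda\in\mathbb Q$. By flatness, $\lambda$ can be computed in cohomology at $t=0$. There Lemma 2.1 gives $c_4(-F)=\Delta$, so $\operatorname{ch}_4(-F)=\frac1{12}L^2-\frac16\Delta$. Since $[E_0]=-[F]+[\mathcal H^2(F)]$, we obtain

$$u_{\le4}=2-L+\tfrac1{12}L^2+\tfrac56\Delta.\tag{8}$$

Lemma 2.3 and Riemann–Roch give

$${}^tu\circ(\operatorname{td}\cdot)\circ u^\vee=\Delta+(\text{terms of codimension}>4),\tag{9}$$

where $u^\vee=\sum(-1)^ku_k$. By Lemma 2.2 and specialization, every projective $X$ of $K3^{[2]}$-type carries a symmetric cycle $L$ and a cycle $u$ satisfying (8) and (9).

Let $z$ be a zero-cycle of degree zero with $L_*z=(L^2)_*z=0$. Correspondences of codimension greater than four kill zero-cycles. So (8) shows that both $u^\vee$ and ${}^tu$ send $z$ to $\frac56z$. Then (9) gives $z=\frac{25}{36}z$, and hence $z=0$.

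This proves (c) ⇒ (a). For $m=1$, note that $L_x=L_y$ implies $L_x^2=L_y^2$. The implications (a) ⇒ (b), (c) are immediate.

It remains to prove (b) ⇒ (a). For $m\ge2$ we have $F_V^{2m+1}\mathrm{CH}_0(X)=0$, because $\dim X=4$. For $m=1$, condition (b) implies that $L_x-L_y$ restricts to zero on every smooth surface. Joshi's theorem gives $L_x=L_y$, which is (c). ∎
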